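\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\mv}[1]{\mbox{\texttt{\textup{(#1)}}}}
\newcommand{\OOO}{\mv{O}}\newcommand{\IIIp}{\mv{I+}}\newcommand{\IIIm}{\mv{I-}}
\newcommand{\RRRp}{\mv{R+}}\newcommand{\CCCp}{\mv{C+}}\newcommand{\PPPp}{\mv{P+}}
\newcommand{\SSS}{\mv{S}}\newcommand{\CCCi}{\mv{C$\infty$}}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}\newcommand{\K}{\mathbb K}
\newcommand{\As}{\mathsf A}\newcommand{\BB}{\mathsf B}\newcommand{\DD}{\mathsf D}
\newcommand{\ee}{\mathbf e}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
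\newcommand{\cok}{\operatorname{cok}}\newcommand{\im}{\operatorname{im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\thecase}[1]{\smallskip\noindent\textsc{Case #1:}\ }
\newcommand{\thestep}[1]{\smallskip\noindent\textsc{Step #1:}\ }

\title[Geometric classification of diagonal-preserving isomorphism]{Geometric classification of diagonal-preserving isomorphism of unital graph $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two unital graph $C^*$-algebras admit an isomorphism matching their diagonals exactly when the graphs are connected by three types of moves. One of these is a restricted Cuntz splice which cannot be omitted, so the result disproves and corrects a conjecture of Eilers and Ruiz. We also reduce the five types of moves known to generate plain isomorphism to four, none of which can be dropped.
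\end{abstract}
\maketitle

\section{Introduction}

Unital graph $C^*$-algebras can be classified by moves on the graphs. Eilers, Restorff, Ruiz and S\o rensen \cite{ERRS} did this up to stable isomorphism. Arklint, Eilers and Ruiz \cite{AER} then proved that $C^*(E)\cong C^*(F)$ precisely when $E$ and $F$ are connected by moves of the five types \OOO, \IIIp, \RRRp, \CCCp\ and \PPPp.

The first three of these moves also preserve the diagonal subalgebra. Eilers and Ruiz \cite{ER} conjectured that they generate diagonal-preserving isomorphism, and that adding the moves \IIIm\ and \SSS\ gives its stable version. They verified this for several classes, including the acyclic graphs, the amplified graphs, and the finite graphs with gauge simple $C^*$-algebras. For finite graphs without sinks or sources the stable statement is due to Matsumoto and Matui \cite{MM} in the irreducible case and to Carlsen, Eilers, Ortega and Restorff \cite{CEOR} in general.

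We settle both questions for all graphs with finitely many vertices. The Cuntz splice \CCCp\ is the standard example of a move which does not respect the diagonal. We show that it does respect it when it is performed in a strongly connected component with infinitely many edges, and we call this special case \CCCi. Our main result, Theorem \ref{main}, is that \emph{diagonal-preserving isomorphism is generated by \OOO, \RRRp\ and \CCCi}. Adding \SSS\ gives the stable version (Theorem \ref{stable}). The move \CCCi\ is needed in both statements, so both conjectures are false as stated (Proposition \ref{counter}). The move \IIIp\ is absent because it turns out to be a composition of \OOO\ and \RRRp\ moves. Hence the theorem of \cite{AER} holds with four types of moves, and all four are necessary (Theorem \ref{four}).

As an application we classify up to isomorphism the simple Leavitt path algebras of graphs with finitely many vertices and infinitely many edges. Building on work of S\o rensen \cite{So}, Ruiz and Tomforde \cite{RT} classified them up to Morita equivalence, and up to isomorphism when the class of the unit is fixed by all automorphisms of $K_0$.

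Invariance of \CCCi\ is proved by an Eilenberg swindle: the splice changes one sign, signs can be changed two at a time, and an infinite emitter provides infinitely many places to put them. Here we view a graph as a list of universal isomorphisms, in the spirit of Bergman \cite{Be}. For the converse we turn an isomorphism of graph groupoids into an equivalence of block matrices, as Boyle and Huang \cite{BH} do for an isomorphism of $K$-webs. We use the chain complex by which Matui \cite{Ma} and Nyland and Ortega \cite{NO} compute groupoid homology. Determinants are controlled by a Whitehead torsion, in an argument inspired by the use of zeta functions in \cite{MM}. For the last step, from matrices of determinant one to moves, we rely on \cite{AER}.

\section{Preliminaries}

\subsection{Notation and conventions}

Graphs are countable, and have finitely many vertices unless we say otherwise. Sinks and infinite emitters are singular, other vertices are regular, and $s_e^*s_e=p_{r(e)}$. The diagonal $\cD_E\subseteq C^*(E)$ is the closed span of the projections $s_\mu s_\mu^*$. We write $L_\ZZ(E)$ for the Leavitt path $*$-algebra over $\ZZ$.

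The boundary path space $\partial E$ consists of the infinite paths and the finite paths ending at a singular vertex. Let $Z(\mu)$ be the set of boundary paths beginning with $\mu$. Removing finitely many sets $Z(\mu e)$ from a set $Z(\mu)$ gives a basis of compact open sets. The shift $\sigma_E$ is defined on paths of positive length, and the graph groupoid is
\[
\cG_E=\{(x,k-l,y)\mid \sigma_E^kx=\sigma_E^ly\}.
\]
Let $SE$ be $E$ with an infinite head attached at every vertex.

\begin{theor}[{\cite{BCW}, \cite[Theorem 1]{Ca}, \cite[Theorem 4.2]{CRS}}]\label{recon}
We have $(C^*(E),\cD_E)\cong(C^*(F),\cD_F)$ if and only if $\cG_E\cong\cG_F$ as topological groupoids, if and only if $L_\ZZ(E)\cong L_\ZZ(F)$ as $*$-rings. Moreover, $(C^*(E)\otimes\K,\cD_E\otimes c_0)\cong(C^*(F)\otimes\K,\cD_F\otimes c_0)$ if and only if $\cG_{SE}\cong\cG_{SF}$.
\end{theor}

\subsection{Legal moves}

We recall the moves from \cite{AER,ER}. Inverses of moves are always allowed.

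\begin{itemize}
\item[\OOO] Partition the edges emitted by a non-sink $w$ into finitely many nonempty sets, at most one of them infinite. Replace $w$ by one vertex for each set, and duplicate the incoming edges.
\item[\IIIm] Partition the edges received by a regular vertex $w$ into $n$ possibly empty sets $\cE_k$. Replace $w$ by vertices $w^k$ receiving $\cE_k$, and duplicate the outgoing edges.
\item[\IIIp] Pass between two results of \IIIm\ with the same graph, $w$ and $n$.
\item[\RRRp] At a regular vertex $w$ without loops, replace each $e\in r^{-1}(w)$ by edges $[ef]$ from $s(e)$ to $r(f)$, for $f\in s^{-1}(w)$. The vertex $w$ remains as a source.
\item[\SSS] Delete a regular source.
\item[\CCCp] At a regular vertex $u$ with two distinct return paths, add vertices $u_1,u_2,u_3$, a loop at each of $u_1$ and $u_2$, and edges $u\rightleftarrows u_1\rightleftarrows u_2$ and $u_3\to u$.
\end{itemize}
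About \PPPp\ we need only that it takes place at a vertex with a loop and no other return path.

\begin{defin}[Move \CCCi]
A \CCCi\ move is a \CCCp\ move at a vertex whose strongly connected component contains infinitely many edges.
\end{defin}

We write $E\approx F$ when $E$ and $F$ are connected by moves of type \OOO\ and \RRRp.

\begin{theor}[\cite{ER}]\label{inv}
The moves \OOO, \IIIp\ and \RRRp\ preserve $(C^*(E),\cD_E)$, the move \SSS\ preserves $(C^*(E)\otimes\K,\cD_E\otimes c_0)$, and \CCCp\ and \PPPp\ preserve $C^*(E)$.
\end{theor}

\subsection{Pairs and canonical form}

An \emph{antenna} at a vertex is a source whose only edge goes to that vertex. By \OOO, any regular source may be split into antennae, and we do so tacitly. Given a graph on the vertices $1,\dots,n$ with adjacency matrix $\As$, put $\BB=\As^T-1$. For an integer vector $\DD$ with entries $d_i\geq1$, the pair $(\DD,\BB)$ denotes this graph with $d_i-1$ antennae added at $i$. The matrix $\BB^\bullet$ consists of the columns of $\BB$ belonging to regular vertices.

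Let $\Gamma$ be the set of strongly connected components of $\{1,\dots,n\}$, with $\gamma\leq\gamma'$ when $\gamma$ can be reached from $\gamma'$. A matrix is \emph{block triangular} if its $(\gamma,\gamma')$ block vanishes unless $\gamma\leq\gamma'$. A subscript $\gamma$ indicates a diagonal block. The pair is in \emph{augmented canonical form} if the following hold for the vertices $1,\dots,n$.
\begin{enumerate}[\rm(I)]
\item Every regular vertex has a loop.
\item If a path of positive length leads from $i$ to $j$, so does an edge.
\item If in (II) $i$ is an infinite emitter, infinitely many edges do.
\item A vertex with two return paths has two loops. Its component $\gamma$ has at least $\max\{3,m+2\}$ regular vertices, where $m$ is the minimal number of generators of $\cok\BB_\gamma^\bullet$.
\end{enumerate}
The components in (IV) are \emph{large}, and their blocks $\BB_\gamma$ have positive entries. The others are \emph{small}. A small component is either a regular vertex with one loop or a singular vertex with none.

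Suppose that the ordered sets $\Gamma$ of two pairs are identified so that corresponding components have equally many regular and equally many singular vertices. A \emph{$\GL_\Gamma$-equivalence} from $(\DD,\BB)$ to $(\DD',\BB')$ consists of block triangular matrices $U,V$, invertible over $\ZZ$, with
\[
U\BB^\bullet=(\BB')^\bullet V.
\]
It is an \emph{$\SL_\Gamma$-equivalence} if all $U_\gamma$ and $V_\gamma$ have determinant $1$. We add a superscript $+$ when $U\DD-\DD'\in\im(\BB')^\bullet$. These equivalence relations make sense for arbitrary integer data, whether or not they describe graphs.

\begin{theor}[{\cite[Proposition 4.3, Theorem 5.4, Corollary 5.5]{AER}}]\label{AER}\mbox{}
\begin{enumerate}[\rm(a)]
\item Every graph can be put in augmented canonical form by moves of type \OOO, \IIIp\ and \RRRp.
\item Two $\SL^+_\Gamma$-equivalent pairs in augmented canonical form are connected by such moves.
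\item If $C^*(E)\cong C^*(F)$, then $E$ and $F$ are connected by moves of type \OOO, \IIIp, \RRRp, \CCCp\ and \PPPp.
\end{enumerate}
\end{theor}

\section{Matrix operations without insplitting}

In \cite{AER} the column operations come from \IIIp. In this section we obtain them from \OOO\ and \RRRp, and then recover \IIIp\ itself.

\subsection{Reduction gives column operations}

A \emph{copy} of a regular vertex $w$ is a new source emitting as many edges to each vertex as $w$ does.

\begin{lemma}\label{exchange}
Let $w$ be a regular vertex of $G$, and let $\cE\subseteq r^{-1}(w)$ contain no loop. Form $G^\cE$ by replacing each $e\in\cE$ by the edges $[ef]$, $f\in s^{-1}(w)$. Then
\[
G+\text{antenna at }w\ \approx\ G^\cE+\text{copy of }w\ \approx\ G^\cE+\text{antenna at }w.
\]
\end{lemma}
\begin{proof}
Add to $G$ a vertex $w'$ with one edge to $w$, and redirect the edges of $r_G^{-1}(w)\setminus\cE$ to $w'$. Now neither $w$ nor $w'$ has a loop. Applying \RRRp\ at $w'$ gives the first graph. Applying it at $w$ gives the second, with $w'$ in the role of $w$. The last equivalence is the first one applied to $G^\cE$ and the empty set.
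\end{proof}

Taking $\cE=\emptyset$, we get
\begin{equation}\label{ant}
(\DD,\BB)\approx(\DD+\BB\ee_j,\BB)\qquad\text{if $j$ is regular and }d_j\geq2.
\end{equation}

\begin{propo}\label{ops}
Suppose that $i\neq j$, that there is an edge from $i$ to $j$, and that $i$ emits at least two edges. The following operations preserve the $\approx$-class of $(\DD,\BB)$:
\begin{enumerate}[\rm(a)]
\item adding row $i$ to row $j$ in both $\DD$ and $\BB$;
\item adding column $j$ to $\DD$, if $j$ is regular and has a loop;
\item adding column $j$ to column $i$, if $i$ and $j$ are regular and have loops.
\end{enumerate}
\end{propo}
\begin{proof}
Part (a) is \cite[Proposition 3.1]{AER}: outsplit $i$ so that one new vertex emits just the given edge, and apply \RRRp\ there.

For (b), apply (a) to the pairs before and after the operation. This makes $d_j\geq2$, and the two results are related by \eqref{ant}.

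If $d_j\geq 2$, then (c) is Lemma \ref{exchange} with $\cE$ consisting of one edge from $i$ to $j$. In general we again apply (a) to both pairs first, using that row and column operations commute. The edges from $i$ to $j$ needed for this exist because $b_{ji}+b_{jj}>0$ and $b_{ji}+b_{ii}>0$.
\end{proof}

\subsection{Insplitting is redundant}

\begin{theor}\label{noI}
Let $G_I$ arise from $G$ by an \IIIm\ move at $w$ with $n$ sets, and let $G'$ be $G$ with $n-1$ antennae at $w$. Then $G_I\approx G'$. In particular, every \IIIp\ move is a composition of moves of type \OOO\ and \RRRp.
\end{theor}
\begin{proof}
We may assume $n\geq2$.

\thecase{1} All loops at $w$, if any, lie in one set, say $\cE_1$. Then there are no edges among $w^2,\dots,w^n$. Applying \RRRp\ at each of them gives $G^\cE$ with $n-1$ copies of $w$, where $\cE=\cE_2\cup\dots\cup\cE_n$. Now use Lemma \ref{exchange}.

\thecase{2} Two sets, say $\cE_1$ and $\cE_2$, contain loops. Let $\mathbf c$ be the column of $\BB_{G_I}$ at $w^1$. By Proposition \ref{ops}(b) with $i=w^2$ and $j=w^1$, we may add antennae to $G_I$ with multiplicities $\mathbf c$. At least one of them is at $w^2$, and we exchange it for a copy of $w^2$. Call the result $G''$.

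Form $H$ from $G$ by adding vertices $w^1,\dots,w^n$ with one edge each to $w$, redirecting $\cE_k$ to $w^k$, and adding antennae with multiplicities $\mathbf c-\ee_{w^2}$. Applying \RRRp\ to $H$ at $w$ gives $G''$. Applying it at $w^1,\dots,w^n$ instead gives $G$ with antennae of multiplicities
\[
n\ee_w+(\BB_G\ee_w-\ee_w)=(n-1)\ee_w+\BB_G\ee_w.
\]
Since $n\geq2$, this graph is equivalent to $G'$ by \eqref{ant}.
\end{proof}

From now on we use Theorem \ref{AER} with \IIIp\ deleted.

\subsection{The Cuntz splice gives a column interchange}

\begin{propo}\label{swap}
Let $E=(\DD,\BB)$ be in augmented canonical form, and let $u$ be a regular vertex in a large component $\gamma$.
\begin{enumerate}[\rm(a)]
\item There is a pair $E^+\approx E$ in augmented canonical form, with one more regular vertex in $\gamma$, which is $\SL_\Gamma^+$-equivalent to $(\DD\oplus0,\BB\oplus(-1))$.
\item Let $\BB'$ be $\BB$ with two regular columns in $\gamma$ interchanged. Then $(\DD,\BB')$ is in augmented canonical form, and $(\DD,\BB')\approx E_C$, where $E_C$ is the result of \CCCp\ at $u$.
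\end{enumerate}
\end{propo}
\begin{proof}
(a) Outsplit $u$ so that one loop is assigned to a new vertex $y$. Let $\jmath$ be the linear map which sends $\ee_u$ to $\ee_u+\ee_y$ and fixes the other basis vectors. The new vector is $\jmath\DD$. The new columns are $\jmath\BB\ee_u-\ee_u$ at $u$, $\ee_u$ at $y$, and $\jmath\BB\ee_i$ at every other $i$. Adding column $y$ to column $u$, subtracting row $u$ from row $y$, and adding row $y$ to row $u$ gives $(\DD\oplus0,\BB\oplus(-1))$.

Starting again from the outsplit graph, use Proposition \ref{ops}(c) to add column $u$ to column $y$ and then column $y$ to column $u$. This restores augmented canonical form, and we let $E^+$ be the result.

(b) The two columns have positive entries in the same places, so $(\DD,\BB')$ is in augmented canonical form. The graph $E_C$ has vector $(\DD\oplus0)+\ee_u+\ee_{u_1}+\ee_{u_2}$, and its columns at $u,u_1,u_2$ are
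\[
\BB\ee_u+\ee_{u_1},\qquad \ee_u+\ee_{u_2},\qquad \ee_{u_1}.
\]
The vector differs from $\DD\oplus0$ by the sum of the last two columns. Subtracting column $u_2$ from column $u$ and row $u_2$ from row $u$, we see that $E_C$ is $\SL^+_\Gamma$-equivalent to $(\DD\oplus0,\BB\oplus S)$ with $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Proposition \ref{ops} takes $E_C$ to augmented canonical form within its $\SL^+_\Gamma$-class: add row $u$ to row $u_1$, row $u_1$ to row $u_2$, column $u$ to column $u_1$, and column $u_1$ to column $u_2$. Two applications of (a) take $(\DD,\BB')$ to a pair in augmented canonical form which is $\SL^+_\Gamma$-equivalent to $(\DD\oplus0,\BB'\oplus(-1_2))$. If $\Pi$ is the matrix of the interchange, then $U=1$ and $V=\Pi\oplus(-S)$ give an $\SL^+_\Gamma$-equivalence between the two direct sums. Theorem \ref{AER}(b) completes the proof.
\end{proof}

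\section{Invariance of the restricted Cuntz splice}

By Theorem \ref{recon}, it is enough to show that \CCCi\ preserves the $*$-ring $L_\ZZ(E)$. We do so by passing through row-finite graphs with infinitely many vertices.

\subsection{Rewriting rules}

Let $P$ be a countable row-finite graph. A \emph{word} is a nonempty finite formal sum of vertices. The graph is specified by its \emph{rules} $x\to b_x$, one for each non-sink $x$, where $b_x=\sum_{s(e)=x}r(e)$. The \emph{defect} of the rule is $x-b_x$. Two words are \emph{equal modulo} a set of rules if they are equal in the commutative monoid with these rules as relations. Each such equality uses only finitely many rules. Taking all rules gives the monoid of $P$.

For a word $d=x_1+\dots+x_k$, put $p_d=\operatorname{diag}(p_{x_1},\dots,p_{x_k})$ and
\[
L(P,d)=p_dM_k(L_\ZZ(P))p_d.
\]

\begin{lemma}\label{tietze}
The following operations preserve the $*$-ring $L(P,d)$ up to isomorphism.
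\begin{enumerate}[\rm(T1)]
\item Replace $d$ by a word equal to it in the monoid of $P$.
\item Add countably many vertices $y$ with rules $y\to b_y$, where each $b_y$ is a word in the old vertices.
\item Keep a set $R$ of rules, and replace the right side of every other rule by a word equal to it modulo $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a matrix $T=p_aTp_b$ a unitary from $b$ to $a$ if $TT^*=p_a$ and $T^*T=p_b$. The ring $L_\ZZ(P)$ is universal for orthogonal projections $p_x$ and unitaries $T_x=(s_e)_{s(e)=x}$ from $b_x$ to $x$. If two words are equal modulo $R$, there is a unitary between them built from the $T_x$ of the rules in $R$ by direct sums, permutations, products and adjoints. This proves (T1).

For (T3), choose such a unitary $W_x$ from the new word $b_x'$ to $b_x$. The assignments $T'_x\mapsto T_xW_x$ and $T_x\mapsto T_x'W_x^*$, fixing the vertices and the generators belonging to $R$, define mutually inverse $*$-homomorphisms.

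For (T2), the new vertices are sources. The corner at the old vertices is therefore spanned by elements $s_\mu s_\nu^*$ with $\mu,\nu$ in $P$, so it is the image of $L_\ZZ(P)$. To see that $L_\ZZ(P)$ embeds, map the larger ring to finite matrices over $L_\ZZ(P)$, indexed by $0$ and the new edges. Send an old generator $a$ to $a\otimes e_{00}$, a new $s_f$ to $p_{r(f)}\otimes e_{f0}$, and a new $p_y$ to $\sum_{s(f)=y}p_{r(f)}\otimes e_{ff}$.
\end{proof}

The \emph{desingularization} $P$ of $E$ is obtained by replacing the edges $e_1,e_2,\dots$ of each infinite emitter $v$ by a tail with rules
\[
v_{n-1}\to r(e_n)+v_n\qquad(n\geq1,\ v_0=v).
\]
It is standard that $L_\ZZ(E)\cong L(P,1_E)$ as $*$-rings, where $1_E$ is the sum of the vertices of $E$. The isomorphism sends $e_n$ to the path which follows the tail to $v_{n-1}$ and then leaves it. See \cite{DT}, and \cite[Section 6]{CS} for general coefficients.

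In a commutative monoid, $a\leq b$ means that $b=a+c$ for some $c$. The next observation goes back to Cuntz \cite{Cu}.

\begin{lemma}\label{group}
Let $N$ be a commutative monoid and $v\in N$. Suppose that $2v\leq v$ and that $x\leq v$ for all $x$ in a generating set. Then $v+N$ maps bijectively onto the Grothendieck group of $N$.
\end{lemma}
\begin{proof}
Every element of $N$ is $\leq v$. Write $v=2v+c$. Then $o=v+c$ is neutral in $v+N$. For $a\in v+N$ we have $a+v\leq o$, so $a$ has an inverse in $v+N$. Thus $v+N$ is a group, and the homomorphism $a\mapsto a+o$ from $N$ to it induces the inverse of the map in question.
\end{proof}

\subsection{An infinite emitter absorbs a sign}

\begin{theor}\label{swindle}
If $E_C$ arises from $E$ by a \CCCi\ move, then $L_\ZZ(E_C)\cong L_\ZZ(E)$ as $*$-rings.
\end{theor}
\begin{proof}
Let the move take place at $u$. The component of $u$ contains vertices $v$ and $z$ with infinitely many edges from $v$ to $z$. Let $P$ be the desingularization of $E$. The rules of those vertices of $P$ which cannot be reached from $v$ will be neither used nor changed, and we leave these vertices out when forming monoids and groups. A word in the remaining vertices, including those added below, is \emph{full} if it contains $v$.

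\thestep{1} \emph{We reduce to two graphs differing in three rules.}
Let $u\to b$ be the rule of $u$ in $P$. Substitute in $b$ the rules of the intermediate vertices on a shortest path from $u$ to $v$. By (T3) we may thus assume that $b$ is full, both in $P$ and in the desingularization of $E_C$. In the latter, remove $u_3$ by (T1) and (T2). Then substitute the rule of $u$ in that of $u_1$, and the result in that of $u_2$. We get a graph $P'$ with the rules
\[
u\to b+u_1,\qquad u_1\to b+2u_1+u_2,\qquad u_2\to b+2u_1+2u_2
\]
and otherwise those of $P$. We have $L_\ZZ(E_C)\cong L(P',d)$ for $d=1_E+u+u_1+u_2$.

Substitutions do not change the monoids. So Lemma \ref{group} applies to the monoids of $P$ and $P'$, and $u,z\geq v$ in both. Choose full words $o$ and $m$ of $P$ whose classes in the Grothendieck group are $0$ and $-u$. Let $Q$ be $P$ with the additional rules $u_1\to o$ and $u_2\to m$. By Lemma \ref{group}, $2u+u_1+u_2=u$ in the monoid of $Q$. Hence
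\[
L(Q,d)\cong L(Q,1_E)\cong L_\ZZ(E).
\]

Put $\rho=u-b$. The defects of the rules of $u,u_1,u_2$ in $P'$ are
\begin{equation}\label{defP}
\rho-u_1,\qquad \rho-u_1-(u+u_2),\qquad \rho-2u_1-(u+u_2).
\end{equation}
Modulo the defects of a finite set $R_1$ of rules common to $P'$ and $Q$, those in $Q$ are
\begin{equation}\label{defQ}
\rho,\qquad u_1-\alpha\rho,\qquad (u+u_2)-\beta\rho
\end{equation}
for some $\alpha,\beta\in\ZZ$. The triples \eqref{defP} and \eqref{defQ} are related by a matrix in $\GL(3,\ZZ)$. In particular, $P'$ and $Q$ have the same Grothendieck group.

\thestep{2} \emph{We prepare the tail of $v$.}
Choose a word $z'$ with the same class as $z$ which contains $3v$, $u_1$, $u_2$ and every vertex of $E$ reachable from $v$. By Lemma \ref{group}, $z=z'$ in both monoids. Enlarge $R_1$ to a finite set containing all common rules used in these two equalities.

Infinitely many rules $v_{n-1}\to z+v_n$ lie outside $R_1$. By (T3) we may replace $z$ by $z'$ in all of them, in both graphs. Next add vertices $y_1,y_2,\dots$ with rules $y_k\to v$ by (T2), and use (T3) to replace one $v$ by $y_k$ in the $k$th modified rule.

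List $u,u_1,u_2,y_1,y_2,\dots$ as $a_1,a_2,\dots$. Let $R$ be the set of rules of all other vertices, which is the same for both graphs. Let $N$ be the monoid defined by the rules in $R$ alone, and let $K$ be its Grothendieck group. The modified tail shows that in $N$ the element $v$ dominates $2v$, each $a_i$, and each vertex of $E$ under consideration. Every tail vertex is dominated by its infinite emitter. So Lemma \ref{group} applies to $N$.

\thestep{3} \emph{The swindle.}
Consider all graphs given by $R$ and rules $a_i\to b_i$ with every $b_i$ full. Such a graph has a sequence of defects $\rho_i=a_i-b_i\in K$. By Lemma \ref{group} every sequence in $K$ occurs, and it determines the graph up to (T3). Hence it determines the $*$-ring $L(\,\cdot\,,d)$.

Let $i\neq j$. Then $b_i=a_j+w$ in $N$ for a full word $w$. Keeping $R$ and the rule of $a_j$, we may replace $b_i$ by $b_j+w$. This replaces $\rho_i$ by $\rho_i+\rho_j$. A single use of (T3) does this, or its inverse, for any family of disjoint pairs $(i,j)$.

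The matrix $-1_2$ is a product of six elementary matrices. So in finitely many steps we may change both signs in each of the pairs $(1,2),(3,4),\dots$, and then in each of the pairs $(2,3),(4,5),\dots$. The net effect is to change the sign of $\rho_1$ only. Together with the elementary matrices, this lets all of $\GL(3,\ZZ)$ act on $(\rho_1,\rho_2,\rho_3)$ without changing the ring.

For the two graphs of Step 2 the sequences agree from the fourth term on. Since $R_1\subseteq R$, their first three terms are \eqref{defP} and \eqref{defQ}. Therefore $L(P',d)\cong L(Q,d)$.
\end{proof}

\section{From groupoids to matrices}

In this section $E=(\DD_E,\BB_E)$ and $F=(\DD_F,\BB_F)$ are in augmented canonical form, and all large components of both graphs have the same number of regular vertices. We fix an isomorphism $\cG_E\cong\cG_F$ and use it to identify the two groupoids with one groupoid $\cG$, with unit space $X$.

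Except for the statement about $\DD_E$ and $\DD_F$ in Theorem \ref{rigid}, everything below applies verbatim to an isomorphism $\cG_{SE}\cong\cG_{SF}$. Indeed, the vertices of the heads behave like antennae: they are regular, and every boundary path leaves them after finitely many steps.

\subsection{Components and chain complexes}

For a component $\gamma$, let $Y_\gamma$ be the set of boundary paths which end in $\gamma$ or eventually stay in $\gamma$. These sets are invariant and partition $X$.

\begin{lemma}\label{strata}
The partitions defined by $E$ and $F$ coincide. They identify $\Gamma_E$ with $\Gamma_F$ as ordered sets, and large components with large components.
\end{lemma}
\begin{proof}
It suffices for the first two claims to show that the orbit of any $x\in Y_\gamma$ has closure $\bigcup_{\gamma'\geq\gamma}Y_{\gamma'}$. A point $y\in Y_{\gamma'}$ has arbitrarily small basic neighborhoods inside sets $Z(\mu)$ with $r(\mu)\in\gamma'$. They miss the orbit unless $\gamma\leq\gamma'$. If $\gamma\leq\gamma'$, we can extend $\mu$ by a path to a tail of $x$. When $y=\mu$ is finite, either $y$ already lies in the orbit, or (III) lets this extension avoid any finite set of first edges. Finally, $\gamma$ is large exactly when $Y_\gamma$ is uncountable.
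\end{proof}

Write $\Gamma$ for the common ordered set. Let $H\subseteq\Gamma$ be either downward closed or a single component, and put $Y=Y_H=\bigcup_{\gamma\in H}Y_\gamma$. In the first case $Y$ is open, and $Y_\gamma$ is closed in $Y_{\leq\gamma}$. We also write $H$ for the corresponding set of vertices, and $H^\bullet$ for the regular ones.

Let $\Lambda=\ZZ[t,t^{-1}]$. Let $c\colon\cG\to\ZZ$ be the continuous cocycle given by the middle coordinate in $\cG_F$. Write $g_E(x)=(x,1,\sigma_Ex)\in\cG_E$. Let $\cC(Y)$ be the module of locally constant, compactly supported functions $Y\to\Lambda$, and let $\cC_E(Y)$ consist of those supported in the domain of $\sigma_E$. Define $\mathcal L_E,\partial_E\colon\cC_E(Y)\to\cC(Y)$ by
\[
(\mathcal L_Ef)(y)=\sum_{\sigma_Ex=y}t^{c(g_E(x))}f(x),\qquad \partial_E=\mathcal L_E-1.
\]
Define an injection $\iota_E\colon\Lambda^H\to\cC(Y)$ by $\iota_E\ee_i=1_{Z(i)\cap Y}$. We make the same definitions for $F$ with the same $c$, so that all weights in $\mathcal L_F$ equal $t$. Every construction and statement in this subsection also has an \emph{untwisted} version, with coefficients in $\ZZ$ and $t=1$.

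\begin{lemma}\label{jacobian}
There is an isomorphism $J\colon\cC_E(Y)\to\cC_F(Y)$ with $\partial_FJ=\partial_E$. It commutes with extension by zero from open sets $Y_H$ and with restriction from $Y_{\leq\gamma}$ to $Y_\gamma$.
\end{lemma}
\begin{proof}
Algebraically, $\cG$ is the free groupoid on the arrows $g_F(x)$. So there is a unique map $g\mapsto[g]_F$ to finitely supported functions on the domain of $\sigma_F$ with
\[
[g_F(x)]_F=\delta_x,\qquad [gh]_F=[g]_F+t^{c(g)}[h]_F.
\]
Checking on generators gives $\partial_F[g]_F=t^{c(g)}\delta_{s(g)}-\delta_{r(g)}$. Put
\[
Jf=\sum_xf(x)[g_E(x)]_F.
\]
On a sufficiently small compact open set $W$ we have $g_E(x)=(\mu y,|\mu|-|\nu|,\nu y)$ for fixed paths $\mu,\nu$ in $F$. There $J1_W$ is a finite $\Lambda$-combination of indicator functions of homeomorphic images of $W$. So the sum is pointwise finite, $J$ maps into $\cC_F(Y)$, and $\partial_FJ=\partial_E$.

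Interchanging $E$ and $F$, and using that $c$ is locally constant, we get $J'$ in the opposite direction. By uniqueness $J'[g]_F=[g]_E$ and $J[g]_E=[g]_F$, so $J'=J^{-1}$. The last claim holds because $[g]_F$ is supported in the orbit of $r(g)$.
\end{proof}

\begin{lemma}\label{model}
On $\Lambda^{H^\bullet}$ we have $\partial_F\iota_F=\iota_F\BB_F(t)$, where $\BB_F(t)$ is the $H\times H^\bullet$ part of $t\As_F^T-1$. Moreover, $\partial_F$ induces a bijection
\[
\cC_F(Y)/\iota_F\Lambda^{H^\bullet}\longrightarrow\cC(Y)/\iota_F\Lambda^H.
\]
The untwisted statement also holds for $E$.
\end{lemma}
\begin{proof}
The first claim is immediate. The paths of length zero in $Y$ are the singular vertices of $H$, so $\cC(Y)$ is the direct sum of $\cC_F(Y)$ and the span of the $\iota_F\ee_w$ with $w\in H$ singular. The inclusion therefore identifies the two quotients. They are spanned by the functions $1_{Z(\mu)\cap Y}$ with $r(\mu)\in H$ and $|\mu|\geq1$, and $\mathcal L_F$ shortens $\mu$. Hence $\mathcal L_F$ is locally nilpotent on the quotient, and $\mathcal L_F-1$ is invertible there.
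\end{proof}

A map of two-term complexes is a \emph{quasi-isomorphism} if it is bijective on kernels and cokernels. By Lemma \ref{model}, $\iota_F$ is one.

\begin{lemma}\label{lift}
Let $N_1\subseteq\cC_E(Y)$ and $N_0\subseteq\cC(Y)$ be free submodules with $\partial_EN_1\subseteq N_0$, whose inclusion is a quasi-isomorphism. There are linear maps $U\colon N_0\to\Lambda^H$, $V\colon N_1\to\Lambda^{H^\bullet}$ and $h\colon N_0\to\cC_F(Y)$ with
\begin{equation}\label{lifteq}
1=\iota_FU+\partial_Fh\ \text{ on }N_0,\qquad J=\iota_FV+h\partial_E\ \text{ on }N_1.
\end{equation}
Any $U,h$ satisfying the first identity can be completed in this way. For every such \emph{lift}, $U\partial_E=\BB_F(t)V$, and $(U,V)$ is a quasi-isomorphism. The other lifts are exactly
\begin{equation}\label{htpy}
(U+\BB_F(t)K,\ V+K\partial_E,\ h-\iota_FK),\qquad K\colon N_0\to\Lambda^{H^\bullet}.
\end{equation}
\end{lemma}
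\begin{proof}
Surjectivity in Lemma \ref{model} lets us define $U$ and $h$ on a basis. On $N_1$ we then have $\partial_F(J-h\partial_E)=\iota_FU\partial_E$. By injectivity in that lemma, $J-h\partial_E=\iota_FV$ for some $V$, and $U\partial_E=\BB_F(t)V$ follows. By \eqref{lifteq}, $\iota_F\circ(U,V)$ is chain homotopic to the quasi-isomorphism $(1,J)$, so $(U,V)$ is a quasi-isomorphism. If $(U',V',h')$ is another lift, then $\partial_F(h-h')=\iota_F(U'-U)$. Hence $h-h'=\iota_FK$ for some $K$, which gives \eqref{htpy}. Conversely, \eqref{htpy} clearly satisfies \eqref{lifteq}.
\end{proof}

\subsection{Finite components give determinant one}

Since signs are the whole issue, we give an explicit formula for the torsion we use. Let $b$ and $b'$ be endomorphisms of free modules $N$ and $N'$ of finite rank over a commutative ring. Let $(U,V)$ be a quasi-isomorphism, with $Ub=b'V$. The mapping cone
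\[
0\longrightarrow N\xrightarrow{\binom Vb}N'\oplus N\xrightarrow{(b',\,-U)}N'\longrightarrow0
\]
is split exact. Choose $T,W$ with $b'T-UW=1$ and put
\[
\tau(U,V)=\det\begin{pmatrix}T&V\\W&b\end{pmatrix}.
\]
This is a unit. It is independent of the splitting, since two splittings differ by a map through $\binom Vb$, and it commutes with change of rings.

\begin{lemma}\label{torsion}\mbox{}
\begin{enumerate}[\rm(a)]
\item $\tau(U,V)\det b'=\det b$.
\item $\tau(U+b'K,V+Kb)=\tau(U,V)$ for all $K\colon N\to N'$.
\item If $N=N'$ and $U$ is invertible, then $\tau(U,V)=\det V/\det U$.
\item If $N=N_1\oplus N_2$ with free summands, $bN_1\subseteq N_1$, and $b$ has determinant $1$ on $N/N_1$, then restricting $(U,V)$ to $N_1$ does not change $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b), multiply the defining matrix on the left by $\left(\begin{smallmatrix}b'&-U\\0&1\end{smallmatrix}\right)$ and by $\left(\begin{smallmatrix}1&K\\0&1\end{smallmatrix}\right)$, respectively. For (c), take $T=0$ and $W=-U^{-1}$. In (d) the restriction is a quasi-isomorphism, so $W$ can be chosen with values in $N_1$. The matrix is then block triangular, and its last diagonal block has determinant $1$.
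\end{proof}

\begin{lemma}\label{positive}
Let $\mu$ be a closed path in $E$ with an exit, let $x=\mu^\infty$, and let $g=(x,|\mu|,x)\in\cG_E$. Then $c(g)>0$.
\end{lemma}
\begin{proof}
As $g$ is not a unit, $c(g)\neq0$. Suppose $c(g)<0$. In $F$ we can then write $x=\lambda\nu^\infty$ and $g^{-1}=(x,|\nu|,x)$. Two open bisections through $g^{-1}$ agree near $g^{-1}$. So on some neighborhood $Z(\lambda\nu^l)$ of $x$, the map $\lambda y\mapsto\lambda\nu y$ of $F$-paths is the map which deletes the prefix $\mu$ from $E$-paths. This neighborhood is mapped into itself, so all of its points equal $\mu^\infty$. But $x$ is not isolated, because $\mu$ has an exit.
\end{proof}

\begin{propo}\label{sign}
Let $\gamma$ be a component without singular vertices in either graph, and suppose that it is large or not minimal in $\Gamma$. Let $(U,V,h)$ be an untwisted lift for $Y=Y_\gamma$ and $N_0=N_1=\iota_E\ZZ^\gamma$. Then $\tau(U,V)=1$ with respect to $b=-(\BB_E)_\gamma$ and $b'=-(\BB_F)_\gamma$.
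\end{propo}
\begin{proof}
The set $Y^0$ of $E$-paths lying entirely in $\gamma$ is compact and open in $Y$. Choose $k\geq1$ so that on $Y^0$ the value $c(g_E(x))$ depends only on the first $k+1$ edges of $x$. Let $N$ be the $\Lambda$-span of the finitely many functions $1_{Z(\mu)\cap Y}$, where $\mu$ is an $E$-path of length $k$ in $\gamma$. Then $\mathcal L_EN\subseteq N$.

A power of $\mathcal L_E$ moves the support of any given function into $Y^0$. After that, each further application lowers the number of edges on which the function depends, until it lies in $N$. So $\mathcal L_E$ is locally nilpotent on $\cC(Y)/N$, and Lemma \ref{lift} gives a lift $(\widetilde U,\widetilde V,\widetilde h)$ for $N_0=N_1=N$. By Lemma \ref{torsion}(a),
\[
\tau(\widetilde U,\widetilde V)\,\det\bigl(1-t(\As_F^T)_\gamma\bigr)=\det(1-\mathcal L_E|_N).
\]
The matrix of $\mathcal L_E|_N$ is a weighted adjacency matrix of the $k$-block graph of $\gamma$. A cycle in that graph corresponds to a closed path in $\gamma$, which has an exit by hypothesis. By Lemma \ref{positive}, its weight is a positive power of $t$. Expanding over families of disjoint cycles, we find that both determinants lie in $1+t\ZZ[t]$. The units of $\Lambda$ are the $\pm t^j$, so $\tau(\widetilde U,\widetilde V)=1$.

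Now put $t=1$. Then $\iota_E\ZZ^\gamma$ is an invariant direct summand of $N$, and $\mathcal L_E$ is nilpotent on the quotient. By Lemma \ref{torsion}(d), the restricted lift has torsion $1$. By \eqref{htpy} and Lemma \ref{torsion}(b), so does $(U,V)$.
\end{proof}

\subsection{Making the matrices invertible}

We need a well-known fact about Nielsen equivalence.

\begin{lemma}\label{nielsen}
Let $A$ be an abelian group generated by $m<n$ elements, and let $\pi,\pi'\colon\ZZ^n\to A$ be surjective. Then $\pi'=\pi S$ for some $S\in\SL(n,\ZZ)$.
\end{lemma}
\begin{proof}
Write $A=\ZZ/q_1\oplus\dots\oplus\ZZ/q_m$ with $q_1\mid\dots\mid q_m$ and $q_i\geq0$, with standard generators $\epsilon_i$. We show by induction on $m$ that elementary operations take every generating $n$-tuple to $(0,\dots,0,\epsilon_1,\dots,\epsilon_m)$. For $m\geq1$ we have $n\geq2$, so Euclid's algorithm makes the last coordinates $(0,\dots,0,1)$. The last element then generates a complement of the sum $A'$ of the first $m-1$ summands. Hence the other elements generate $A'$. Use them to turn the last element into $\epsilon_m$, and apply the induction hypothesis to $A'$.
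\end{proof}

\begin{theor}\label{rigid}
Corresponding components of $E$ and $F$ have equally many regular and equally many singular vertices. There is a $\GL^+_\Gamma$-equivalence $(U,V)$ from $E$ to $F$ such that
\begin{equation}\label{dets}
\begin{aligned}
\det U_\gamma&=1&&\text{for all }\gamma,\\
\det V_\gamma&=1&&\text{for all $\gamma$ containing only finitely many edges.}
\end{aligned}
\end{equation}
An isomorphism $\cG_{SE}\cong\cG_{SF}$ gives a $\GL_\Gamma$-equivalence satisfying \eqref{dets}.
\end{theor}
\begin{proof}
We work untwisted. Apply Lemma \ref{lift} with $Y=X$ to the image of $\iota_E$, which we identify with the complex $\BB_E^\bullet$. For $i\in\gamma$, use Lemma \ref{model} on $Y_{\leq\gamma}$ to choose $U\ee_i$ and $h\ee_i$ supported on the components $\leq\gamma$. Then $U$ is block triangular, and by \eqref{lifteq} so is $V$. Restricting \eqref{lifteq} to $Y_\gamma$ shows that $(U_\gamma,V_\gamma)$ belongs to a lift for $Y_\gamma$, so it is a quasi-isomorphism.

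The number of singular vertices in $\gamma$ is $\rank\cok\BB_\gamma^\bullet-\rank\ker\BB_\gamma^\bullet$, so it is the same in $E$ and $F$. With Lemma \ref{strata} and our assumption on large components, this gives the first claim.

Let $\gamma$ be large, and let $\pi$ be the quotient map onto $\cok(\BB_F^\bullet)_\gamma$. By (IV) and Lemma \ref{nielsen}, $\pi U_\gamma=\pi S$ with $\det S=1$. Thus $S=U_\gamma+(\BB^\bullet_F)_\gamma K_\gamma$ for some $K_\gamma$. Changing the lift by \eqref{htpy} with a block diagonal $K$, we may assume $\det U_\gamma=1$ for all large $\gamma$.

If $\gamma$ is small, then $Y_\gamma$ is discrete. Summation over $Y_\gamma$ vanishes on the image of $\partial_F$, and takes the value $1$ on the images of the basis vector under both $\iota_E$ and $\iota_F$. So $U_\gamma=1$. Since all $U_\gamma$ are now invertible, the five lemma shows that all $V_\gamma$ are.

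A component with finitely many edges is either a single singular vertex, in which case $V_\gamma$ is empty, or has no singular vertices. In the latter case Proposition \ref{sign} and Lemma \ref{torsion}(c) give $\det V_\gamma=1$, unless $\gamma$ is a loop without an exit. But then its column in $\BB_F$ is zero, so we may replace $V_\gamma$ by $1$ without changing $\BB_F^\bullet V$.

Finally, if $a$ is an antenna at $j$, then $\partial_E1_{Z(a)}=\iota_E\ee_j-1_{Z(a)}$, and likewise in $F$. Modulo $\im\partial_E=\im\partial_F$ we therefore have
\[
\iota_FU\DD_E\equiv\iota_E\DD_E\equiv1_X\equiv\iota_F\DD_F.
\]
By Lemma \ref{model}, $U\DD_E-\DD_F\in\im\BB_F^\bullet$.
\end{proof}

\section{Conclusion}

\begin{theor}\label{main}
For graphs $E$ and $F$ with finitely many vertices, the following are equivalent:
\begin{enumerate}[\rm(1)]
\item $E$ and $F$ are connected by moves of type \OOO, \RRRp\ and \CCCi;
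\item $(C^*(E),\cD_E)\cong(C^*(F),\cD_F)$;
\item $\cG_E\cong\cG_F$;
\item $L_\ZZ(E)\cong L_\ZZ(F)$ as $*$-rings.
\end{enumerate}
If both graphs are in augmented canonical form and all their large components have the same number of regular vertices, we may add
\begin{enumerate}[\rm(1)]\setcounter{enumi}{4}
\item for some identification $\Gamma_E=\Gamma_F$ there is a $\GL_\Gamma^+$-equivalence satisfying \eqref{dets}.
\end{enumerate}
\end{theor}
\begin{proof}
Conditions (2)--(4) are equivalent by Theorem \ref{recon}, and they follow from (1) by Theorems \ref{inv} and \ref{swindle}. By Theorem \ref{AER}(a) and Proposition \ref{swap}(a), the hypothesis of (5) can always be arranged by moves of type \OOO\ and \RRRp. Then (3) implies (5) by Theorem \ref{rigid}.

Assume (5). A component $\gamma$ with $\det V_\gamma=-1$ is large and has infinitely many edges. By Proposition \ref{swap}(b), moves of type \OOO, \RRRp\ and \CCCi\ interchange two regular columns of $\BB_F$ in $\gamma$. This interchanges two rows of $V$ and leaves $U$, $\DD_F$ and $\im\BB_F^\bullet$ unchanged. After doing so for every such $\gamma$ we have an $\SL_\Gamma^+$-equivalence, and (1) follows from Theorems \ref{AER}(b) and \ref{noI}.
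\end{proof}

\begin{theor}\label{stable}
We have $(C^*(E)\otimes\K,\cD_E\otimes c_0)\cong(C^*(F)\otimes\K,\cD_F\otimes c_0)$ if and only if $E$ and $F$ are connected by moves of type \OOO, \RRRp, \SSS\ and \CCCi.
\end{theor}
\begin{proof}
The moves preserve the stabilized pair by Theorems \ref{inv} and \ref{main}. Conversely, the previous proof, with the last statement of Theorem \ref{rigid}, reduces us to pairs in augmented canonical form with an $\SL_\Gamma$-equivalence $(U,V)$.

By \SSS\ we may choose $\DD_E$ and $\DD_F$ freely. Since $U_\gamma=1$ on small components, we can choose $\DD_E$, working downwards through $\Gamma$, so that $U\DD_E$ is positive on all of them. The matrix $\BB_F^\bullet$ is nonnegative, and its diagonal blocks at large components are positive. So $\DD_F=U\DD_E+\BB_F^\bullet\mathbf y$ is positive when all entries of $\mathbf y$ are large. Now Theorem \ref{AER}(b) applies.
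\end{proof}

\begin{theor}\label{four}
We have $C^*(E)\cong C^*(F)$ if and only if $E$ and $F$ are connected by moves of type \OOO, \RRRp, \CCCp\ and \PPPp. None of the four types can be omitted.
\end{theor}
\begin{proof}
The first claim follows from Theorems \ref{inv}, \ref{AER}(c) and \ref{noI}.

The graphs $\bullet\rightrightarrows\bullet$ and $\bullet\to\bullet\to\bullet$ both give $M_3(\mathbb C)$. All graphs with this algebra are acyclic, so only \OOO\ and \RRRp\ are available. Both are needed, since \RRRp\ preserves the number of vertices and \OOO\ preserves the maximal length of a path.

For graphs giving $\mathcal O_2$ the move \PPPp\ is unavailable. The moves \OOO\ and \RRRp\ preserve $\det(1-\As)=\pm1$ by \cite{PS}, while \CCCp\ changes its sign. So \CCCp\ is needed.

The two graphs of \cite[Figure 1]{ERRS} have stably isomorphic algebras, but are not connected by the moves of \cite{So}, of which \OOO, \RRRp\ and \CCCp\ are compositions. Both have $(K_0,K_0^+,[1])=(\ZZ,\NN_0,1)$, so their algebras are isomorphic by the unital classification in \cite{ERRS}. Hence \PPPp\ is needed.
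\end{proof}

Next we show that \CCCi\ cannot be omitted from Theorem \ref{main} or Theorem \ref{stable}. We use a variant of the determinant of Parry and Sullivan \cite{PS}.

\begin{propo}\label{counter}
Let $E$ have adjacency matrix
\[
\begin{bmatrix}1&1&0\\0&\infty&1\\0&1&0\end{bmatrix},
\]
and let $F$ be the result of \CCCp\ at the third vertex. Then $(C^*(E),\cD_E)\cong(C^*(F),\cD_F)$, but $E$ and $F$ are not connected by moves of type \OOO, \IIIp, \IIIm, \RRRp\ and \SSS.
\end{propo}
\begin{proof}
The splice is a \CCCi\ move, which gives the first claim. For the second, Theorem \ref{noI} shows that it suffices to consider \OOO, \RRRp\ and \SSS. These preserve the number of singular vertices. For a graph $G$ with exactly one singular vertex, let $\delta_G(\mathbf x)$ be the determinant of $1-\As_G$ with the singular row replaced by $\mathbf x$. Put $\delta(G)=\delta_G(\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$.

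An \RRRp\ move at $w$ adds multiples of row $w$ to other regular rows, so it preserves $\delta$. Every \OOO\ move is a composition of splittings into two vertices $w^1,w^2$ with $w^2$ regular. After such a splitting, subtract column $w^1$ from column $w^2$ and, if $w^1$ is regular, add row $w^2$ to row $w^1$. Column $w^2$ becomes $\ee_{w^2}$, and the complementary minor is the original determinant. So \OOO\ preserves $\delta$.

The quotient map $C^*(E)\to C(\mathbb T)$ belonging to the first vertex identifies $K_0(C^*(E))$ with $\ZZ$ as an ordered group. So if $G$ is connected to $E$ by our moves, then $K_0(C^*(G))\cong\ZZ$ in such a way that vertices have nonnegative classes and $[\mathbf 1]>0$. The functional $\delta_G$ vanishes on the regular rows of $1-\As_G$, so it is a multiple of the class map $\ZZ^{G^0}\to K_0(C^*(G))=\ZZ$. Adding a regular source with adjacency row $\mathbf a\geq0$ changes $\delta_G(\mathbf 1)$ to $\delta_G(\mathbf 1+\mathbf a)$, which has the same sign.

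Thus the sign of $\delta$ is constant on the class of $E$. Direct computation gives $\delta(E)=1$ and $\delta(F)=-1$.
\end{proof}

The conjectures of \cite{ER} do hold away from one kind of subquotient. The hypothesis below covers all finite graphs and all type I algebras.

\begin{corol}
Suppose that no purely infinite simple subquotient of $C^*(E)$ has $\rank K_0=\rank K_1+1$. Then \CCCi\ may be omitted from Theorems \ref{main} and \ref{stable}.
\end{corol}
\begin{proof}
A large component gives a purely infinite simple subquotient for which $\rank K_0-\rank K_1$ is the number of its singular vertices. So in the proof of Theorem \ref{main}, a component with $\det V_\gamma=-1$ has at least two singular vertices. Relabel $F$ by interchanging two singular and two regular vertices of $\gamma$. This preserves $\det U_\gamma$ and changes the sign of $\det V_\gamma$.
\end{proof}

\begin{corol}\label{KP}
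Let $E$ and $F$ have finitely many vertices, infinitely many edges and simple $C^*$-algebras, and let $k$ be a field. The following are equivalent:
\begin{enumerate}[\rm(1)]
\item $(K_0(C^*(E)),[1])\cong(K_0(C^*(F)),[1])$, and $E$ and $F$ have equally many singular vertices;
\item $C^*(E)\cong C^*(F)$;
\item $(C^*(E),\cD_E)\cong(C^*(F),\cD_F)$;
\item $L_k(E)\cong L_k(F)$ as rings.
\end{enumerate}
\end{corol}
\begin{proof}
The algebras are purely infinite, $K_1$ is free, and $\rank K_0-\rank K_1>0$ is the number of singular vertices. So (1) implies (2) by the Kirchberg--Phillips theorem.

Given (2), connect $E$ to $F$ as in Theorem \ref{four}. In a graph along the way, a component containing a cycle and only finitely many edges would give a nonzero subquotient with $\rank K_0=\rank K_1$, which simplicity rules out. So no \PPPp\ move occurs and every \CCCp\ move is a \CCCi\ move. This gives (3).

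Condition (3) implies (4) because $L_k(E)=k\otimes L_\ZZ(E)$. Finally, $L_k(E)$ has the same pointed $K_0$-group as $C^*(E)$, and by \cite{RT} the number of singular vertices is a Morita invariant of these rings. So (4) implies (1).
\end{proof}

\begin{remar}
The move \CCCi\ is needed in Theorem \ref{main} already for $\mathcal O_\infty$. The graphs with adjacency matrices
\[
\begin{bmatrix}\infty\end{bmatrix}\qquad\text{and}\qquad\begin{bmatrix}\infty&1&0\\1&2&0\\1&0&0\end{bmatrix}
\]
satisfy the conditions of Corollary \ref{KP}, but have $\delta=1$ and $\delta=-1$. Our swindle needs an infinite emitter, so it says nothing about whether the Cuntz splice preserves $L_k(E)$ for finite $E$. Nor have we addressed the conjectures of \cite{ER} which involve the gauge action.
\end{remar}

\begin{thebibliography}{CEOR}
\bibitem[AER]{AER} S.~E. Arklint, S.~Eilers and E.~Ruiz, \emph{Geometric classification of isomorphism of unital graph $C^*$-algebras}, New York J. Math. \textbf{28} (2022), 927--957. Numbering as in arXiv:1910.11514.
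\bibitem[Be]{Be} G.~M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974), 33--88.
\bibitem[BH]{BH} M.~Boyle and D.~Huang, \emph{Poset block equivalence of integral matrices}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3861--3886.
\bibitem[BCW]{BCW} N.~Brownlowe, T.~M. Carlsen and M.~F. Whittaker, \emph{Graph algebras and orbit equivalence}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 389--417.
\bibitem[Ca]{Ca} T.~M. Carlsen, \emph{$*$-isomorphism of Leavitt path algebras over $\ZZ$}, Adv. Math. \textbf{324} (2018), 326--335.
\bibitem[CEOR]{CEOR} T.~M. Carlsen, S.~Eilers, E.~Ortega and G.~Restorff, \emph{Flow equivalence and orbit equivalence for shifts of finite type and isomorphism of their groupoids}, J. Math. Anal. Appl. \textbf{469} (2019), 1088--1110.
\bibitem[CRS]{CRS} T.~M. Carlsen, E.~Ruiz and A.~Sims, \emph{Equivalence and stable isomorphism of groupoids, and diagonal-preserving stable isomorphisms of graph $C^*$-algebras and Leavitt path algebras}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1581--1592.
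\bibitem[CS]{CS} L.~O. Clark and A.~Sims, \emph{Equivalent groupoids have Morita equivalent Steinberg algebras}, J. Pure Appl. Algebra \textbf{219} (2015), 2062--2075.
\bibitem[Cu]{Cu} J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. \textbf{113} (1981), 181--197.
\bibitem[DT]{DT} D.~Drinen and M.~Tomforde, \emph{The $C^*$-algebras of arbitrary graphs}, Rocky Mountain J. Math. \textbf{35} (2005), 105--135.
\bibitem[ERRS]{ERRS} S.~Eilers, G.~Restorff, E.~Ruiz and A.~P.~W. S\o rensen, \emph{The complete classification of unital graph $C^*$-algebras: geometric and strong}, Duke Math. J. \textbf{170} (2021), 2421--2517.
\bibitem[ER]{ER} S.~Eilers and E.~Ruiz, \emph{Refined moves for structure-preserving isomorphism of graph $C^*$-algebras}, arXiv:1908.03714.
\bibitem[MM]{MM} K.~Matsumoto and H.~Matui, \emph{Continuous orbit equivalence of topological Markov shifts and Cuntz--Krieger algebras}, Kyoto J. Math. \textbf{54} (2014), 863--877.
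\bibitem[Ma]{Ma} H.~Matui, \emph{Homology and topological full groups of \'etale groupoids on totally disconnected spaces}, Proc. Lond. Math. Soc. \textbf{104} (2012), 27--56.
\bibitem[NO]{NO} P.~Nyland and E.~Ortega, \emph{Matui's AH conjecture for graph groupoids}, arXiv:2003.14055.
\bibitem[PS]{PS} W.~Parry and D.~Sullivan, \emph{A topological invariant of flows on $1$-dimensional spaces}, Topology \textbf{14} (1975), 297--299.
\bibitem[RT]{RT} E.~Ruiz and M.~Tomforde, \emph{Classification of unital simple Leavitt path algebras of infinite graphs}, J. Algebra \textbf{384} (2013), 45--83.
\bibitem[S\o]{So} A.~P.~W. S\o rensen, \emph{Geometric classification of simple graph algebras}, Ergodic Theory Dynam. Systems \textbf{33} (2013), 1199--1220.
\end{thebibliography}

\end{document}
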